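# Soliton resolution for the Hirota–Satsuma system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove soliton resolution for the integrable Hirota–Satsuma system with positive coupling, for every initial datum in $L^2\times L^2$. No smallness, weight or spectral hypothesis is imposed. The solution splits into solitons, breathers and clusters of these with a common velocity, plus a remainder that tends to zero in the uniformly local $L^2$ norm, and in $L^\infty$ for data of finite energy. The coherent structures are given by the zeros of one analytic function of the datum. The proof shows that every long-time limit along a moving frame has all of its mass in the discrete spectrum.

## 1. Introduction

We are concerned with the behavior as $t\to+\infty$ of real solutions of
$$
u_t=\tfrac12u_{xxx}+3uu_x+6vv_x,\qquad v_t=-v_{xxx}-3uv_x,\qquad x\in\mathbb R. \tag{1.1}
$$
This is the integrable case of the system introduced by Hirota and Satsuma [18] for two long waves with different dispersion relations. Its Lax pair is due to Dodd and Fordy [10]. Any positive coefficient of $vv_x$ can be scaled to $6$. The flow conserves the mass and the energy,
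$$
\int (u^2+2v^2)\,dx,\qquad \int (u_x^2+4v_x^2-2u^3-4uv^2)\,dx .
$$

The Cauchy problem was studied by Feng [13], Alvarez-Samaniego and Carvajal [1], Yang and Zhang [26] and Deiga [9]. We use [26, Theorem 1.5]: for every $s\ge0$, (1.1) is globally well-posed in $H^s\times H^s$, and the solution map is continuous into $C([0,T];H^s\times H^s)$ for every $T$.

The dynamics combines features of two scalar equations.

1. Linear waves in $u$ move to the right and solitons move to the left, so they separate, as for KdV.
2. Linear waves in $v$ move to the left. There are also breathers of every negative velocity and arbitrarily small mass. These travel inside the radiation, as for the focusing modified KdV equation.

The soliton resolution conjecture predicts that only solitons, breathers and decaying radiation survive. For localized data it is known for KdV [11]. Under spectral assumptions, the steepest descent method of Deift and Zhou [7] gives it for the cubic Schrödinger equation [3] and for equations with a third-order Lax operator [4, 20]. For the Benjamin–Ono equation there is an approach through an explicit formula [15, 24]. For (1.1) we know of no description of general large solutions, even with Schwartz data. (The equation of the same name in [27] is a different one, with a $3\times3$ Lax pair.)

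Here we treat all data of finite mass. Such data are allowed to have infinitely many discrete spectral points, multiple ones, embedded spectrum and spectral singularities.

### 1.1. Notation

We write $q=(u,v)$, $|q|^2=u^2+2v^2$ and
$$
\|q\|^2=\int|q|^2,\qquad \|q\|_{\rm ul}^2=\sup_y\int_y^{y+1}|q|^2 .
$$
The standard basis of $\mathbb C^2$ is $e_1,e_2$, and $\sigma_3=\operatorname{diag}(1,-1)$. The matrix $J$ is given by $Je_1=e_2$, $Je_2=-e_1$.

For $k=\xi+i\eta$ we use the sectors
$$
S=\{|\eta|<\xi\},\qquad S_+=\{0<\eta<\xi\},\qquad \Pi=\{\xi>0,\ \eta>0\}.
$$
The ray $\xi=\eta>0$ is called the *diagonal*. We put $k^*=\eta+i\xi$ if $\eta\ge0$, and $k^*=|\eta|-i\xi$ if $\eta<0$. For a sector $\Sigma$ let $\varrho_\Sigma(k)=(1+|k|^2)/\operatorname{dist}(k,\partial\Sigma)$. Zeros are always counted with multiplicity.

### 1.2. The spectral problem

Let $Q=uI+vJ$. Then (1.1) is equivalent to $L_t=[P,L]$, where
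$$
L=\sigma_3(\partial_x^2+Q),\qquad P=2\partial_x^3+3u\partial_x+\tfrac32u_x+3v_xJ .
$$
For $q\in L^2$ the operator $L$ is self-adjoint on $H^2$.

Let $w'=u$. We show in Section 2 that for $k\in S$ the equation $L\psi=k^2\psi$ has a Jost solution $\psi_1$ with
$$
e^{-kx+w/2k}\,\psi_1\longrightarrow\begin{cases}e_1,&x\to-\infty,\\ a(k)e_1,&x\to+\infty.\end{cases}
$$
The function $a=a(k;q)$ is analytic in $S$, real on the real axis, and conserved by the flow. Let $Z(q)$ be the collection of its zeros. To $z=\xi+i\eta\in\overline S$ we attach a velocity and a mass,
$$
V(z)=-2(\xi^2+4\xi|\eta|+\eta^2),\qquad m(z)=\tfrac{16}3\operatorname{Re}(z^3-z^{*3})=\tfrac83(\xi-|\eta|)\,|V(z)|.
$$
We write $m(Z)=\sum_{z\in Z}m(z)$.

### 1.3. Solitons, breathers and clusters

For real $z>0$ the soliton profile is $\mathsf B_{z,s}=(2z^2\operatorname{sech}^2zx,\,0)$, independently of $s$.

For $z\in S_+$ put $\alpha=\xi-\eta$, $\beta=\xi+\eta$, $X=\alpha x$, $Y=\beta x+s$ and
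$$
\tau=\cosh2X+\frac{(\alpha^2+\beta^2)^2}{\beta^2(\beta^2-\alpha^2)}-\frac{\alpha^2}{\beta^2}\cos2Y .
$$
The breather profile $\mathsf B_{z,s}=(u,v)$ is
$$
u=2(\log\tau)_{xx},\qquad v=\frac{4\sqrt2\,\alpha}{\beta\tau}\Big[(\beta^2-\alpha^2)\cosh X\cos Y-2\alpha\beta\sinh X\sin Y\Big]. \tag{1.2}
$$
In both cases $\mathsf B_{z,s(t)}(x-V(z)t)$ solves (1.1) when $\dot s=-2\beta(\alpha^2+\beta^2)$.

Structures of equal velocity need not separate, so we have to allow them to move together.

**Definition 1.1.** A nonzero $\phi\in L^2$ is a *cluster of velocity $c$* if

- $V(z)=c$ for all $z\in Z(\phi)$;
- $\|\phi\|^2=m(Z(\phi))$;
- a real zero $\kappa$, if there is one, is simple, and $\psi_1(\cdot,\kappa)\in H^2$.

### 1.4. Main results

**Theorem 1.2.** *Let $q_0\in L^2\times L^2$, let $q(t)$ be the solution of (1.1), and let $Z=Z(q_0)$. Then $m(Z)\le\|q_0\|^2$. There is a function $\varepsilon(t)\to0$ such that, for every large $t$,*
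$$
q(t)=\sum_{j=1}^{K}\phi_j+r,
$$
*where the $\phi_j$ are clusters of velocities $c_j$, the objects $K,\phi_j,c_j,r$ depend on $t$, and the following hold with $\varepsilon=\varepsilon(t)$.*

1. *The remainder satisfies $\|r\|_{\rm ul}\le\varepsilon$ and $\big|\,\|r\|^2-\|q_0\|^2+m(Z)\big|\le\varepsilon$.*
2. *The collections $Z(\phi_j)$ together form a subcollection of $Z$. The omitted zeros have total mass at most $\varepsilon$.*
3. *The clusters are localized and separated:*
$$
\|\phi_j\|_{L^2(|x-c_jt|>\varepsilon t)}\le\varepsilon\|\phi_j\|,\qquad \sum_{i\ne j}\int|\phi_i||\phi_j|\le\varepsilon .
$$
4. *If $q_0\in H^1\times H^1$, then $\|r\|_{L^\infty}\le\varepsilon$.*

*Moreover, $\|q(t)\|_{\rm ul}\to0$ if and only if $Z$ is empty.*

Clusters with finitely many zeros are explicit.

**Theorem 1.3.** *Let $\phi=(u,v)$ be a cluster with $N<\infty$ zeros. There are a row $\chi$ of $N$ exponential polynomials, with exponents among $\pm z,\pm iz$ for $z\in Z(\phi)$, and a positive definite matrix $\Gamma(x)$ with $\Gamma'=-\chi^*\chi$, such that*
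$$
u=2(\log\det\Gamma)'',\qquad v=-2\operatorname{Im}(\chi'\Gamma^{-1}\chi^*). \tag{1.3}
$$
*If $Z(\phi)$ is one real zero $z$, or one simple pair $z,\bar z$ with $z\in S_+$, then $\phi$ is a translate of some $\mathsf B_{z,s}$.*

The two theorems give the familiar form of the conjecture when the velocities are distinct.

**Corollary 1.4.** *Suppose that the zeros $z\in Z(q_0)$ with $\operatorname{Im}z\ge0$ are simple and have distinct velocities. Then there are finite sets $Z_t$ of such zeros, containing each one for large $t$, and functions $s_z(t)$ and $x_z(t)=V(z)t+o(t)$, such that*
$$
\Big\|q(t)-\sum_{z\in Z_t}\mathsf B_{z,s_z(t)}(\cdot-x_z(t))\Big\|_{\rm ul}\longrightarrow0 .
$$
*For $H^1$ data the convergence holds in $L^\infty$.*

**Remark 1.5.** We claim no rate of convergence and no asymptotic formula for $r$. A cluster with infinitely many zeros can appear only if infinitely many zeros of $a$ have exactly the same velocity. For such a cluster we give no closed formula. Section 8 shows that a finite Darboux transformation takes it to a potential of arbitrarily small mass.

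### 1.5. The method

We study local limits of $q(\cdot+x_n,t_n)$ as $t_n\to\infty$. The radiation in $v$ belongs to the diagonal, where the problem reduces to a unitary $2\times2$ problem (Section 4). The radiation in $u$ belongs to the real axis, where self-adjointness gives Hardy space bounds (Section 5). On both rays the limit has no reflection and no singular part. A Liouville argument then identifies its mass (Section 6).

Several ingredients come from earlier work.

- That limits of a potential should be reflectionless is the theme of Remling's theorem for spatial shifts [25]. The role of the $L^2$ condition goes back to Deift and Killip [6].
- Section 2 uses Hartman–Wintner asymptotics [17] and the exterior products of Beals, Deift and Tomei [2].
- Equicontinuity is obtained as in [22]. The factorization of $a$ along a profile decomposition [16] follows Killip and Visan [21].
- We sort zeros by level curves of the breather velocity, and reach rough data through well-posedness and continuity of the spectral data, as do Chen and Liu [5] for mKdV. For the second device see also [8].
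- Darboux transformations for (1.1) were found in [23, 19].

The function theory we need is collected in Appendix A.

## 2. Jost solutions

We identify a solution $\psi$ of $L\psi=k^2\psi$ with $F=(\psi,\psi')\in\mathbb C^4$. The form $\omega(F,\tilde F)=\psi'^T\sigma_3\tilde\psi-\psi^T\sigma_3\tilde\psi'$ satisfies
$$
\partial_x\omega=(L\psi)^T\tilde\psi-\psi^TL\tilde\psi . \tag{2.1}
$$
Put $e_3=e_2$, $e_4=e_1$ and
$$
(\mu_1,\mu_2,\mu_3,\mu_4)=(k,-ik,ik,-k),\qquad \mathbf e_j=(e_j,\mu_je_j),\qquad \theta_j=\mu_jx-\frac{w}{2\mu_j}.
$$
In the basis $\mathbf e_j$ the equation reads
$$
F'=(\operatorname{diag}(\mu_j)+B)F,\qquad B_{ij}=-\frac{e_i^TQe_j}{2\mu_i}. \tag{2.2}
$$
Note that $\theta_j'=\mu_j+B_{jj}$.

**Lemma 2.1.** *Let $D=\operatorname{diag}(0,D_2,\dots,D_n)$ with $\operatorname{Re}D_j\le-\gamma<0$. Let $A\in L^2$ be matrix valued with $A_{11}=0$. Then $Y'=(D+A)Y$ has a unique solution tending to $(1,0,\dots,0)$ at $-\infty$. It tends to a multiple of this vector at $+\infty$. Every solution bounded near $-\infty$ is a multiple of it. If $A=A^1+A^2$ with $A^1_{11}=0$, then*
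$$
\log\|Y\|_\infty\le C\big(1+\|A^1\|_{L^1}+\gamma^{-1}\|A^2\|_{L^2}^2\big).
$$
*The solution is analytic in $(D,A)$ with values in $L^\infty$. On bounded sets, $Y(y)$ is a Lipschitz function of $A|_{(-\infty,y)}\in L^2$, uniformly in $y$.*

*Proof.* Write $Y=(Y_1,Y_\perp)$ and consider
$$
Y_1=1+\int_{-\infty}^xA_{1\perp}Y_\perp,\qquad Y_\perp=\int_{-\infty}^xe^{D_\perp(x-y)}(AY)_\perp(y)\,dy .
$$
Use the norm $\|Y\|_\infty+\sqrt\gamma\,\|Y_\perp\|_2$. By Young's inequality, the integral operator on an interval $I$ has norm at most $C(\|A^1\|_{L^1(I)}+\gamma^{-1/2}\|A^2\|_{L^2(I)})$. Divide $\mathbb R$ into $O(1+\|A^1\|_1+\gamma^{-1}\|A^2\|_2^2)$ intervals on which this is at most $1/2$, and solve successively. This gives existence, the bound, and the dependence on parameters.

Since $Y_\perp\in H^1$ and $Y_1'\in L^1$, the limit at $+\infty$ exists. A solution bounded near $-\infty$ satisfies the second equation by Duhamel's formula. Hence it satisfies the first with some constant in place of $1$. ∎

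For $k\in S$ the exponent $\mu_1$ has strictly the largest real part. For $k\in\Pi$ the same is true of $\mu_1+\mu_2$ in the system induced on $\Lambda^2\mathbb C^4$. Lemma 2.1 and its mirror image therefore give solutions
$$
F_1=e^{\theta_1}f_1,\quad F_4=e^{\theta_4}f_4\quad(k\in S),\qquad \Psi_\mp=e^{\pm(\theta_1+\theta_2)}h_\mp\quad(k\in\Pi).
$$
For $k\in S_+$ define two more solutions $F_j=e^{\theta_j}f_j$ by
$$
f_2=\frac1{2k}\iota_{f_4}h_-,\qquad f_3=-\frac1{2k}\iota_{f_1}h_+,\qquad \iota_f(g\wedge g')=\omega(g,f)g'-\omega(g',f)g .
$$
The limits of these functions are as follows. The table defines $a$ and $d$.

| | $f_1$ | $f_4$ | $h_-$ | $h_+$ | $f_2$ | $f_3$ |
|---|---|---|---|---|---|---|
| $x\to-\infty$ | $\mathbf e_1$ | $a\mathbf e_4$ | $\mathbf e_1\wedge\mathbf e_2$ | $d\,\mathbf e_4\wedge\mathbf e_3$ | $a\mathbf e_2$ | $d\mathbf e_3$ |
| $x\to+\infty$ | $a\mathbf e_1$ | $\mathbf e_4$ | $d\,\mathbf e_1\wedge\mathbf e_2$ | $\mathbf e_4\wedge\mathbf e_3$ | $d\mathbf e_2$ | $a\mathbf e_3$ |

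The same $a$ and $d$ occur at both ends because $\omega(F_1,F_4)$ and $\Psi_-\wedge\Psi_+$ are constant. Evaluation at infinity, and uniqueness in Lemma 2.1, give
$$
\omega(F_1,F_4)=2ka,\qquad \omega(F_2,F_3)=2ik\,ad,\qquad F_1\wedge F_2=a\Psi_- , \tag{2.3}
$$
and $\omega(F_i,F_j)=0$ when $i+j\ne5$.

Let $\psi_j$ and $p_j$ be the $\mathbb C^2$-valued first halves of $F_j$ and $f_j$. Let $\delta(x,k)$ be the corresponding $2\times2$ minor of $h_-$, so that $\det(p_1,p_2)=a\delta$. The functions $f_j,h_\pm,a,d$ do not depend on the choice of $w$, and they commute with translations of $q$. The functions $f_1,f_4,a$ are real for real $k$.

Uniformly in $x$ and on bounded sets of $L^2$, Lemma 2.1 gives
$$
\log\big(|f_1|+|f_4|+|a|\big)\le C\varrho_S^3,\qquad \log\big(|h_\pm|+|d|+|\delta|\big)\le C\varrho_\Pi^3 . \tag{2.4}
$$
With the same uniformity, $a,d,\delta\to1$ as $k\to\infty$ along interior rays. Splitting $q$ into a compactly supported part and a small tail, we also get
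$$
\log^+|a(k)|=o(|k|^{-3})\quad\text{as }k\to0\text{ along any ray in }S. \tag{2.5}
$$

**Lemma 2.2.** *The functions $d$ and $\delta$ have no zeros in $\Pi$, and $|\log|d||+|\log|\delta||\le C\varrho_\Pi^N$ for some $N$, with the uniformity of (2.4). The bivector $\Psi_-$ is decomposable and so defines a plane $E(k)$ of solutions. We have $d(k^*)=\overline{d(k)}$. On the diagonal, $E(k)$ is invariant under $\mathcal C\psi=J\bar\psi$.*

*Proof.* If $q$ has compact support, $\Psi_\mp$ represents the plane of solutions decaying at $\mp\infty$. A zero of $d$ would give a nonreal eigenvalue of $L$. A zero of $\delta(x,\cdot)$ would give a nonreal Dirichlet eigenvalue on $(-\infty,x)$. Both contradict (2.1). For general $q$, decomposability follows by approximation and nonvanishing by Hurwitz's theorem. Lemma A.2 gives the bound.

The map $\mathcal C$ takes solutions at $k$ to solutions at $k^*$. It sends $\mathbf e_1(k)$ to $\mathbf e_2(k^*)$ and $\mathbf e_2(k)$ to $-\mathbf e_1(k^*)$. By uniqueness $\mathcal C\Psi_-(k)=\Psi_-(k^*)$, which gives the last two assertions. ∎

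**Lemma 2.3.** *As $k\to+\infty$, uniformly on bounded sets of $L^2$,*
$$
\|q\|^2+8k^3(a(k)-1)=\int\Big[\frac{s^2}{4k^2+s^2}|\hat u|^2+2\,\frac{s^4+2k^2s^2}{4k^4+s^4}|\hat v|^2\Big]ds+O(k^{-3/2}),
$$
*where the Fourier transform is unitary. In particular $k^3\log a(k)\to-\|q\|^2/8$.*

*Proof.* The integral operator in Lemma 2.1 now has norm $O(k^{-3/2})$. Its Neumann series gives
$$
a-1=\sum_{j=2}^4\iint_{y<x}B_{1j}(x)e^{(\mu_j-k)(x-y)}B_{j1}(y)\,dy\,dx+O(k^{-9/2}).
$$
By (2.2) and Plancherel's theorem the sum equals
$$
-\frac1{2k}\int\Big[\frac{|\hat u|^2}{4k^2+s^2}+\frac{(2k^2-s^2)|\hat v|^2}{4k^4+s^4}\Big]ds .\qquad∎
$$

A superscript $\phi$ will mark objects that belong to a potential $\phi$.

**Lemma 2.4.** *Let $q_n$ be bounded in $L^2$ and let $q_n\to\phi$ in $L^2_{\rm loc}$. Along a subsequence, locally uniformly in $(x,k)$,*
$$
f_1^n\to\alpha_-f_1^\phi,\qquad f_4^n\to\alpha_+f_4^\phi,\qquad h_\pm^n\to\nu_\pm h_\pm^\phi ,
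$$
*where $\alpha_\pm(k)$ are analytic in $S$, and $\nu_\pm(k)$ are analytic and zero-free in $\Pi$. Consequently*
$$
a^n\to\alpha_-\alpha_+a^\phi,\quad d^n\to\nu_-\nu_+d^\phi,\quad f_2^n\to\alpha_+\nu_-f_2^\phi,\quad f_3^n\to\alpha_-\nu_+f_3^\phi .
$$
*Also $a(k;q_n)-a(k;\phi)\,a(k;q_n-\phi)\to0$.*

*Proof.* Limits exist by (2.4), Montel's theorem and the Arzelà–Ascoli theorem. They are bounded solutions of the equations for $\phi$, so Lemma 2.1 identifies them up to factors. The lower bound on $d^n$ shows that $\nu_\pm\ne0$.

Let $\tilde\alpha_\pm$ be the factors for the sequence $q_n-\phi$, whose local limit is $0$. The Lipschitz bound in Lemma 2.1 gives
$$
|\alpha_-f_1^\phi(y)-\tilde\alpha_-\mathbf e_1|\le C\|\phi\|_{L^2(-\infty,y)} .
$$
Letting $y\to-\infty$ we get $\tilde\alpha_-=\alpha_-$. Likewise $\tilde\alpha_+=\alpha_+$. This proves the last assertion. ∎

**Lemma 2.5.** *For each compact $\mathcal K\subset S$ there is $\epsilon>0$ such that $a(\cdot;q)$ has no zeros in $\mathcal K$ whenever $q\in L^2$ and $\|q\|_{\rm ul}\le\epsilon$.*

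*Proof.* Let $\mathcal V_j$ be the cone of vectors whose $j$-th coordinate in the basis $(\mathbf e_i)$ has modulus at least twice the Euclidean norm of the others. The free propagator over a unit interval maps $\mathcal V_1$ into a strictly narrower cone. So for small $\epsilon$ the true propagator preserves $\mathcal V_1$. Hence $F_1(x)\in\mathcal V_1$ for all $x$, and similarly $F_4(x)\in\mathcal V_4$. Nonzero vectors from these two cones have nonzero $\omega$-product, so $a\neq0$ by (2.3). ∎

## 3. Time evolution and profiles

Let $q(t)$ be a solution with $q_0\in L^2$. From now on $w(x,t)$ is the continuous function with
$$
w_x=u,\qquad w_t=\tfrac12u_{xx}+\tfrac32|q|^2,\qquad w(0,0)=0,
$$
and $\theta_j=\mu_jx+2\mu_j^3t-w/(2\mu_j)$.

Let $\chi_R$ be a smooth bump of integral one at scale $R\ge1$. Then
$$
\Big|\frac d{dt}\int\chi_Rw\Big|\le \frac CR,\qquad \Big|w(x,t)-\int\chi_Rw\Big|\le C(R+|x|)^{1/2}.
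$$
Taking $R=1+t^{2/3}$ gives
$$
|w(x,t)|\le C(1+|x|^{1/2}+t^{1/3}). \tag{3.1}
$$

**Proposition 3.1.** *The functions $a$ and $d$ do not depend on $t$. There is a $4\times4$ matrix $T(x,t,k)$, entire in $k$, with*
$$
F_j(x,t)=TF_j(0,0),\qquad \Psi_\pm(x,t)=(T\wedge T)\Psi_\pm(0,0).
$$
*It is real for real $k$, and it commutes with $\mathcal C$ on the diagonal.*

*Proof.* First let $q_0\in H^\infty$. The equations $L\psi=k^2\psi$ and $\psi_t=P\psi$ are compatible, and we let $T$ be their fundamental matrix. It has the stated symmetries because $P$ is real and commutes with $J$.

Write the time equation as $F_t=\mathcal PF$. In the basis $(\mathbf e_j)$ we have $\mathcal P\to\operatorname{diag}(2\mu_j^3)$ as $|x|\to\infty$, and also $w_t\to0$. The function $\partial_tF_1-\mathcal PF_1$ solves (2.2). After multiplication by $e^{-\theta_1}$ it tends to $0$ at $-\infty$ and to $a_t\mathbf e_1$ at $+\infty$. By Lemma 2.1 it vanishes, and $a_t=0$. The same argument applies to $F_4$ and $\Psi_\pm$.

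For $j=2,3$, expand the solution $\partial_tF_j-\mathcal PF_j$ in the basis $F_1,\dots,F_4$, at a point $k$ with $a(k)\neq0$. It is $o(|e^{\theta_j}|)$ at both ends, so it vanishes as well.

For $q_0\in L^2$ we approximate by smooth solutions. Then $w$ and the Jost solutions converge, so it suffices to show that $T$ converges locally uniformly. Fix a compact set of $k$, and put $\ell(\psi)=\int\chi\,(\psi,\psi')\,dx$ for a narrow bump $\chi$. At each time, $\ell$ is an isomorphism from the solution space onto $\mathbb C^4$. After integration by parts, $\ell(P\psi)$ involves only $q,\psi,\psi'$. Thus $\ell(\psi)$ obeys a linear ordinary differential equation in $t$ whose matrix is a continuous function of $q(t)\in L^2$. The convergence follows. ∎

The mass and $a$ are conserved, and both multipliers in Lemma 2.3 are at least $1/5$ for $|s|\ge k$. Hence
$$
\lim_{k\to\infty}\ \sup_t\int_{|s|\ge k}|\hat q(s,t)|^2ds=0 .
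$$
So the translates of the functions $q(t)$ form a precompact set in $L^2_{\rm loc}$.

We call $\phi$ a *profile* if, for some sequences,
$$
t_n\to\infty,\qquad x_n/t_n\to c\in[-\infty,\infty],\qquad q(\cdot+x_n,t_n)\to\phi\ \text{ in }L^2_{\rm loc}.
$$

**Proposition 3.2.** *Every nonzero profile is a cluster of velocity $c$.*

The proof occupies Sections 4–6. We pass to a subsequence as in Lemma 2.4. A superscript $n$ denotes evaluation at $(x_n+y,t_n)$ with $y$ fixed. The functions $a,d$ without superscript belong to $q_0$. Thus $a=\alpha_-\alpha_+a^\phi$, and in particular $\alpha_\pm\not\equiv0$.

For $\eta\ge0$ the signs of the phases are read off from
$$
\begin{aligned}
\operatorname{Re}(\theta_1-\theta_2)&=(\xi-\eta)\Big(x-V(k)t-\frac w{2|k|^2}\Big),\\
\operatorname{Re}\theta_2&=\eta\Big(x-2(3\xi^2-\eta^2)t-\frac w{2|k|^2}\Big).
\end{aligned} \tag{3.2}
$$
By (3.1), the terms with $w$ are $o(|x_n|+t_n)$ along our sequence.

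## 4. Conjugation near the diagonal

Since $\delta\ne0$, an element of $E(k)$ is determined by the value of $\psi$ at any one point. So $T$ induces a $2\times2$ matrix sending $\psi(0,0)$ to $\psi(x,t)$. It is analytic in $\Pi$, with determinant $e^{\theta_1+\theta_2}\delta(x,t)/\delta(0,0)$. Let $\mathcal N(x,t,k)$ be this matrix divided by $e^{(\theta_1+\theta_2)/2}\sqrt{\delta(x,t)}/\sqrt{\delta(0,0)}$. Square roots are normalized to tend to $1$ as $k\to\infty$.

On the diagonal the induced matrix commutes with $\mathcal C$, so it is a positive multiple of an element of $SU(2)$. Therefore **$\mathcal N$ is unitary on the diagonal.**

For $k\in S_+$ put
$$
\tilde p_1=\frac{p_1}{\sqrt\delta},\qquad \tilde p_2=\frac{p_2}{\sqrt{d\delta}},\qquad b=\frac a{\sqrt d}=\det(\tilde p_1,\tilde p_2),\qquad \vartheta=\frac{\theta_1-\theta_2}2 .
$$
Then $\tilde p_1\to e_1$ as $x\to-\infty$, and $\tilde p_2\to e_2$ as $x\to+\infty$. Moreover
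$$
\mathcal N\tilde p_1(0,0)=e^{\vartheta}\tilde p_1(x,t),\qquad \mathcal N\tilde p_2(0,0)=e^{-\vartheta}\tilde p_2(x,t). \tag{4.1}
$$

Let $\gamma(k)$ be the distance to the diagonal. In this section a *half-disc* is the part in $S_+$ of a small disc centered on the diagonal.

**Lemma 4.1.** *On a half-disc, $|\tilde p_1|$, $|\tilde p_2|$ and $|b|$ are at most $e^{C\gamma}$, uniformly in $x$ and on bounded sets of $L^2$.*

*Proof.* By continuity we may assume that $q$ has compact support. Then $f_1$ and $f_4$ continue analytically to all $k\ne0$. So $\tilde p_1,\tilde p_2$ continue to $\Pi$, where they keep the limits $e_1,e_2$ and satisfy (4.1) with $t=0$. On the diagonal $\mathcal N$ is unitary and $\vartheta$ is imaginary, so $|\tilde p_j|=1$ there. By (2.4) and Lemma 2.2, $\log|\tilde p_j|\le C\gamma^{-3}$. Now apply Lemma A.1(b). ∎

Lemma 2.4 now reads
$$
\tilde p_1^n\to\beta_-\tilde p_1^\phi,\qquad \tilde p_2^n\to\beta_+\tilde p_2^\phi,\qquad b=\beta_-\beta_+b^\phi,\qquad \beta_\pm=\alpha_\pm/\sqrt{\nu_\pm}.
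$$
Letting $y\to\pm\infty$ in Lemma 4.1 gives $|\beta_\pm|\le e^{C\gamma}$.

Fix $y_0$, and let a superscript $0$ denote evaluation at $(y_0,0)$. Put $\mathcal N_n=\mathcal N^n(\mathcal N^0)^{-1}$ and $\vartheta_n=\vartheta^n-\vartheta^0$. By (4.1) and Cramer's rule,
$$
b\,\mathcal N_n=e^{\vartheta_n}\tilde p_1^n\det(\cdot,\tilde p_2^0)+e^{-\vartheta_n}\tilde p_2^n\det(\tilde p_1^0,\cdot). \tag{4.2}
$$

**Lemma 4.2.** *Let $V(k_0)\ne c$. If $k_0\in S_+$, then $a^\phi(k_0)\ne0$. If $k_0$ is on the diagonal, then $|\log|b^\phi||\le C\gamma$ on a half-disc at $k_0$.*

*Proof.* Suppose $c>V(k_0)$. The other case is the same with the two terms in (4.2) exchanged. By (3.2), $\operatorname{Re}\vartheta_n\to+\infty$ at points of $S_+$ near $k_0$. Hence, away from the zeros of $b$,
$$
e^{-\vartheta_n}\mathcal N_n\longrightarrow\frac{\tilde p_1^\phi(y)\det(\cdot,\tilde p_2^0)}{\beta_+b^\phi}. \tag{4.3}
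$$

Let $k_0\in S_+$. The left side is analytic near $k_0$ and converges uniformly on a small circle around it. By the maximum principle the limit has no pole. Its numerator is nonzero at $k_0$ if $-y$ and $y_0$ are large. So $b^\phi(k_0)\ne0$.

Now let $k_0$ be on the diagonal. The function $U_n=\log\|e^{-\vartheta_n}\mathcal N_n\|$, with the operator norm, is subharmonic and vanishes on the diagonal. For large $n$ we have $\operatorname{Re}\vartheta_n\ge0$ on a fixed half-disc. There (4.2) gives $U_n\le C+\log^-|b|$. This majorant is integrable near $k_0$, because $b$ is bounded, analytic and not identically zero.

Lemma A.1(b) gives $U_n\le C\gamma$ on a smaller half-disc, with $C$ independent of $n,y,y_0$. Use this in (4.3), and then let $y\to-\infty$ and $y_0\to+\infty$. We obtain $|\beta_+b^\phi|\ge e^{-C\gamma}$. Since $|\beta_+|$ and $|b^\phi|$ are at most $e^{C\gamma}$, the lemma follows. ∎

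If $-\infty<c<0$, one point of the diagonal remains, namely $k_*=(1+i)\sqrt{-c/12}$. There $b^\phi$ could still have a singular inner factor. We exclude it by differentiating (4.2) in $k$. Let $\Delta\subset S_+$ be a small disc tangent to the diagonal at $k_*$, and let $\operatorname{ty}$ be the type at $k_*$ defined in Appendix A.

**Lemma 4.3.** $\operatorname{ty}(b^\phi)=0$.

*Proof.* We first claim that, for any $L^2$ potential and any $x$, some component of $\tilde p_j(x,\cdot)$ has type zero. Suppose both had type at least $s>0$. The matrices $e^{\pm\vartheta}\mathcal N$ and their inverses are bounded on $\Delta$, so by (4.1) the same would hold at every $x$. But $\tilde p_j\to e_j$ boundedly at one end of the line, which contradicts Lemma A.3.

Take $y=y_0=0$, choose $\zeta,\tilde\zeta\in\mathbb C^2$, and set
$$
A_n=\zeta^T\tilde p_1^n\det(\tilde\zeta,\tilde p_2^0),\qquad B_n=\zeta^T\tilde p_2^n\det(\tilde p_1^0,\tilde\zeta).
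$$
These functions are uniformly bounded on a half-disc at $k_*$. By the claim, for generic $\zeta,\tilde\zeta$ their limits $A,B$ satisfy $\operatorname{ty}(A)=\operatorname{ty}(\beta_-)$ and $\operatorname{ty}(B)=\operatorname{ty}(\beta_+)$.

By (4.2),
$$
D_n:=e^{\vartheta_n}A_n+e^{-\vartheta_n}B_n=b\,\zeta^T\mathcal N_n\tilde\zeta ,
$$
so $\operatorname{ty}(D_n)\ge\operatorname{ty}(b)$. With primes denoting $\partial_k$, consider
$$
E_n:=D_n'\,e^{-\vartheta_n}B_n-D_n\,(e^{-\vartheta_n}B_n)'=A_n'B_n-A_nB_n'+2\vartheta_n'A_nB_n .
$$
On $\Delta$ we have $|A_n'|+|B_n'|\le C/\gamma\le C|k-k_*|^{-2}$. So the second expression shows that $(k-k_*)^2E_n/t_n$ is uniformly bounded on $\Delta$. Its limit is
$$
(k-k_*)^2\big((1+i)c+6(1-i)k^2\big)AB .
$$

Now fix $n$. At the point of the normal at distance $s$ from $k_*$, use Lemma A.3 and Cauchy's estimate on a disc of radius $s^2$. This gives
$$
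|D_n|+|D_n'|\le C_ns^{-2}e^{-\operatorname{ty}(b)/s}.
$$
So the first expression shows that $(k-k_*)^2E_n$ has type at least $\operatorname{ty}(b)$. By Lemma A.3 the limit does too. Therefore
$$
\operatorname{ty}(\beta_-)+\operatorname{ty}(\beta_+)\ge\operatorname{ty}(b)=\operatorname{ty}(\beta_-)+\operatorname{ty}(\beta_+)+\operatorname{ty}(b^\phi).
$$
All these types are finite and nonnegative, which proves the lemma. ∎

## 5. The real axis

**Lemma 5.1.** *If $\kappa>0$ and $V(\kappa)\ne c$, then $a^\phi(\kappa)\ne0$.*

*Proof.* In $S_+$ we have
$$
T(x,t)=\sum_{j=1}^4e^{\theta_j}f_j(x,t)\,\frac{\omega(\cdot,f_{5-j}(0,0))}{\omega(F_j,F_{5-j})}.
$$
Suppose $c>V(\kappa)$. By (3.2), $\operatorname{Re}\theta_1^n-|\operatorname{Re}\theta_2^n|\to+\infty$ uniformly on the upper half of a small disc about $\kappa$. By (2.3), (2.4), Lemma 2.2 and reality, $\log^+\|e^{-\theta_1^n}T^n\|\le C|\eta|^{-N}$ on the disc.

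These functions are analytic on the whole disc, so Lemma A.1(a) bounds them near $\kappa$, uniformly in $n$. Off the axis they converge to
$$
\frac{f_1^\phi(y)\,\omega(\cdot,f_4(0,0))}{2k\,\alpha_+a^\phi}.
$$
The numerator does not vanish, so $a^\phi(\kappa)\ne0$. If $c<V(\kappa)$, use $e^{\theta_1^n}T^n$ instead. ∎

For $k\in S_+$, the relations (2.3) show that the kernel of $(L-k^2)^{-1}$ is
$$
G(x',x)=G(x,x')^T=-\frac{\psi_1(x')\psi_4(x)^T}{2ka}-\frac{\psi_2(x')\psi_3(x)^T}{2ik\,ad},\qquad x'\le x. \tag{5.1}
$$
The kernel is analytic in $\Pi$, and for $\zeta\in\mathbb R^2$
$$
\operatorname{Im}\zeta^TG(x,x)\zeta=2\xi\eta\int|G(x',x)\zeta|^2dx'\ge0. \tag{5.2}
$$

**Lemma 5.2.** *Each $k_0>0$ has a neighborhood $I\subset\mathbb R$ and a number $\eta_0>0$ such that*
$$
\sup_{0<\eta<\eta_0}\int_I\big(|p_2/d|^2+|p_3/d|^2\big)(x,\xi+i\eta)\,d\xi\le C,
$$
*uniformly in $x$ and on bounded sets of $L^2$.*

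*Proof.* Let $W=\operatorname{Im}\operatorname{tr}G(x,x)$. This is a positive harmonic function in $\Pi$. By (5.1) it is uniformly bounded at a fixed point of large modulus. The Poisson representation then bounds $\int_IW\,d\xi$. So it suffices to prove
$$
|p_j/d|^2\le C(1+W)\quad\text{near }k_0,\qquad j=2,3. \tag{5.3}
$$
By continuity we may assume that $q$ is supported in $[-R,R]$, with $R>|x|$.

For $x'<-R$ we have $e_2^T\psi_1(x')=0$ and $e_2^T\psi_2(x')=ae^{\theta_2(x')}$. Keeping only this component and this half-line in (5.2), we find
$$
W\ge\frac{\xi}{4|k|^2}\,e^{2\operatorname{Re}(\theta_2(-R)-\theta_2(x))}\,|p_3/d|^2 .
$$
The exponential tends to $1$ as $\eta\to0$. Hence, for a constant $C_0$ depending only on $k_0$, the subharmonic function
$$
\log|p_3/d|^2-\log\big(C_0(1+W)\big)
$$
has nonpositive upper limits on the axis near $k_0$. It is at most $C\eta^{-N}$ by (2.4) and Lemma 2.2, with $C$ independent of $R$. Lemma A.1(b) gives (5.3) for $j=3$. For $j=2$ use the half-line $x'>R$. ∎

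For $\zeta\in\mathbb R^2$ define
$$
g_\zeta(y,k)=\frac{(\zeta^Tp_2^\phi)(\zeta^Tp_3^\phi)}{a^\phi d^\phi}.
$$

**Lemma 5.3.** *For every $y$, the function $g_\zeta(y,\cdot)$ continues analytically across $(0,\infty)$ and is real there. Any real zero $\kappa$ of $a^\phi$ is simple, and $\psi_1^\phi(\cdot,\kappa)\in H^2$.*

*Proof.* *Step 1: the boundary values are real.* Put $\hat F_j=F_j/d$ and $\hat p_j=p_j/d$ for $j=2,3$. By Lemma 5.2, $\hat p_j$ has boundary values on $(0,\infty)$, both nontangentially almost everywhere and in $L^2_{\rm loc}$. So does $\hat F_j(0,0)$, because a solution is determined by its values at two nearby points, analytically and locally in $k$.

Thus $\omega(\hat F_2,\hat F_3)=2ika/d$ has finite boundary values. They are nonzero almost everywhere by Privalov's uniqueness theorem. For almost every $k>0$, therefore, $\hat F_2,\hat F_3$ form a basis of the $\omega$-complement of the real vectors $F_1,F_4$. Hence
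$$
\overline{\hat F_3}=s_2(k)\hat F_2+s_3(k)\hat F_3 .
$$
The coefficients do not depend on $(x,t)$, since $T$ is real. Since $\omega(\overline{\hat F_3},\hat F_3)$ is imaginary, $s_2a/d$ is real. As $\theta_2$ is imaginary on the axis, we obtain
$$
\overline{\hat p_3^n}=s_2\hat p_2^n+s_3e^{-2\theta_2^n}\hat p_3^n\qquad\text{a.e.} \tag{5.4}
$$

For analytic functions obeying the bound of Lemma 5.2, locally uniform convergence in $\eta>0$ implies weak $L^2_{\rm loc}$ convergence of the boundary values. This follows from Stokes' formula
$$
\int f\varphi\,d\xi=2i\iint f\,\bar\partial\varphi\,d\xi\,d\eta,\qquad \varphi\in C_c^\infty(I\times[0,\eta_0)).
$$
It applies to $\hat p_j^n$, whose limit we call $\hat p_j^\infty$.

Suppose $c>6k_0^2$. By (3.2), for large $n$ we have $|e^{-2\theta_2^n}|\le1$ on a small rectangle above $k_0$, and $e^{-2\theta_2^n}\to0$ inside it. So $e^{-2\theta_2^n}\hat p_3^n$ tends weakly to zero on the axis. Test (5.4) on sets where $s_2,s_3$ are bounded. This gives $\overline{\hat p_3^\infty}=s_2\hat p_2^\infty$ almost everywhere near $k_0$. By Lemma 2.4,
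$$
g_\zeta=\frac da\,(\zeta^T\hat p_2^\infty)(\zeta^T\hat p_3^\infty).
$$
Its boundary values are therefore $\bar s_2(d/a)|\zeta^T\hat p_2^\infty|^2$, which are real.

If $c<6k_0^2$, exchange the indices $2$ and $3$. Thus $g_\zeta$ is real almost everywhere on $(0,\infty)$.

*Step 2: continuation.* By (5.1) and (5.2) for the potential $\phi$, the function
$$
G_\zeta=-\frac{(\zeta^Tp_1^\phi)(\zeta^Tp_4^\phi)}{2ka^\phi}+\frac{ig_\zeta}{2k} \tag{5.5}
$$
has nonnegative imaginary part. Near a real point where $a^\phi\ne0$ the first term is bounded. So $C+g_\zeta/2k$ has real part at least $1$ for some $C$. Its argument is a bounded harmonic function with boundary values zero almost everywhere. By reflection, $g_\zeta$ continues analytically.

Near a real zero $\kappa$, formula (5.5) and the Herglotz bound $|G_\zeta|\le C/\eta$ give $|g_\zeta|\le C|\eta|^{-N}$. Lemma A.1(a), on discs of radius $|k-\kappa|/2$, shows that $g_\zeta$ has at most a pole at $\kappa$. On the axis $g_\zeta/2k=\operatorname{Im}G_\zeta$, which is locally integrable. So there is no pole.

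*Step 3: real zeros.* The first term of (5.5) now has the same pole as the Herglotz function $G_\zeta$. This pole is at most simple, with nonpositive residue. For suitable $y$ and $\zeta$ the numerator is nonzero at $\kappa$, so the zero is simple.

At $k=\kappa$ the quadratic form $(\zeta^T\psi_1^\phi)(\zeta^T\psi_4^\phi)$ is semidefinite in $\zeta$. So the two vectors are linearly dependent at every $y$. Near $-\infty$ write $\psi_4^\phi=s(y)\psi_1^\phi$. Then
$$
0=\omega(F_1^\phi,F_4^\phi)=-s'\,(\psi_1^\phi)^T\sigma_3\psi_1^\phi .
$$
Since $p_1^\phi\to e_1$, the function $s$ is constant near $-\infty$. The two solutions are therefore proportional, and $\psi_1^\phi$ decays exponentially at both ends. ∎

**Lemma 5.4.** *The function $\log|d^\phi/a^\phi|$ continues harmonically across $(0,\infty)$ and equals a constant $c_0$ there.*

*Proof.* All objects in this proof belong to $\phi$. Let $g=g_{e_1}+g_{e_2}$. By (2.1), $\partial_y\omega(\partial_kF_2,F_3)=2k\psi_2^T\psi_3$. Hence
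$$
I_R(k):=\int_{-R}^R\Big(g-1+\frac u{2k^2}\Big)dy=\Big[\frac{\omega(\partial_kf_2,f_3)}{2k\,ad}\Big]_{-R}^{R}\longrightarrow i\,\partial_k\log\frac da
$$
as $R\to\infty$, at points of $S_+$ where $a\ne0$.

Take a small disc about a real point, containing no nonreal zero of $a$. There $\log^+|g|\le C|\eta|^{-N}$ uniformly in $y$. By Lemma A.1(a), $g$ is locally bounded uniformly in $y$, so $I_R$ is analytic in the disc. The second expression for $I_R$ gives $\log^+|I_R|\le C|\eta|^{-N}$ uniformly in $R$. So the $I_R$ form a normal family. Their limit is analytic across the axis and real on it, which proves the lemma. ∎

## 6. The trace formula

We now finish the proof of Proposition 3.2. All objects in this section belong to $\phi$, and $Z=Z(\phi)$. By Lemmas 4.2 and 5.1, $V=c$ on $Z$. In view of Lemma 5.3 it remains to prove
$$
\|\phi\|^2=m(Z). \tag{6.1}
$$
If $c\ge0$ or $c=-\infty$, then $Z$ is empty, there is no point $k_*$, and (6.1) says that $\phi=0$. Otherwise $Z$ lies on a compact arc and can accumulate only at $k_*$ and $\bar k_*$. Since $b$ is bounded near $k_*$, the Blaschke condition $\sum_Z|z-z^*|<\infty$ holds.

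*Step 1: a harmonic function in the punctured plane.* Define $H$ in the right half-plane by
$$
H(k)=\log|a(k)|\quad(k\in S),\qquad H(k^*)=\log|d(k)/a(k)|\quad(k\in S_+),\qquad H(\bar k)=H(k).
$$
For $k\in S_+$ we have
$$
H(k)=\tfrac12\log|d(k)|+\log|b(k)|,\qquad H(k^*)=\tfrac12\log|d(k^*)|-\log|b(k)|.
$$
By Lemma 4.2 and reflection, $H$ is harmonic across the diagonal except possibly at $k_*$. By Lemma 5.4, $H=c_0$ on $i\mathbb R\setminus\{0\}$.

Put
$$
\ell_z(k)=\log\Big|\frac{k-z}{k+\bar z}\Big|+2\operatorname{Re}z\,\operatorname{Re}\frac1k,\qquad H_Z=\sum_{z\in Z}(\ell_z-\ell_{z^*}).
$$
Here $\ell_{z^*}=0$ for real $z$. The series converges by the Blaschke condition and vanishes on the imaginary axis. It is $O(1/|k|)$ near $0$ and near $\infty$, and
$$
H_Z(k)=-\frac{m(Z)}{8k^3}+O(k^{-5}),\qquad k\to+\infty. \tag{6.2}
$$

Let $U=H-H_Z-c_0$. The logarithmic singularities cancel. To treat $k_*$, consider on a half-disc there the function
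$$
\log|b|-\sum_{z\in Z\cap S_+}\log\Big|\frac{k-z}{k-z^*}\Big| .
$$
It is harmonic and bounded above, and it tends to zero on the diameter away from $k_*$. By Lemma 4.3 its Poisson representation has no point mass at $k_*$. So it continues by odd reflection, and $U$ is harmonic near $k_*$.

Thus $U$ is harmonic in the right half-plane and vanishes on $i\mathbb R\setminus\{0\}$. Extend it by odd reflection to $\mathbb C\setminus\{0\}$.

*Step 2: $U=0$.* By (2.4), $U\le C\varrho_S^3$ in $S$. Since $H(k)+H(k^*)=\log|d(k)|$, we also have $U(k)+U(k^*)\le C\varrho_\Pi^3$ in $\Pi$. Lemma A.2 and the symmetries give
$$
|U(re^{i\varphi})|\le C(r+r^{-1})^N|\sin4\varphi|^{-N}.
$$
Lemma A.1(a), applied on annuli, removes the last factor. So $U$ has a finite Fourier expansion. By symmetry it has the form
$$
U=\sum_{n\text{ odd}}C_nr^n\cos n\varphi .
$$

As $k\to+\infty$, Lemma 2.3 and (6.2) give $U=-c_0+O(k^{-3})$. Hence $c_0=0$, and only terms with $n\le-3$ occur.

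Suppose $U\ne0$, and let $n$ be the most negative index with $C_n\neq0$. By (2.5), $C_n\cos n\varphi\le0$ for all $|\varphi|<\pi/4$. But $\cos n\varphi$ changes sign on this interval when $|n|\ge3$. Hence $U=0$.

Comparing Lemma 2.3 with (6.2) gives (6.1). This proves Proposition 3.2. ∎

## 7. Long-time asymptotics

*Proof of Theorem 1.2.* Let $t_n\to\infty$ and $r_n^0=q(t_n)$. We pass to subsequences freely.

Given $r_n^K$, let $\epsilon_K=\limsup_n\|r_n^K\|_{\rm ul}$. If $\epsilon_K=0$, stop. Otherwise the precompactness from Section 3 gives points $x_n^{K+1}$ such that
$$
r_n^K(\cdot+x_n^{K+1})\to\phi^{K+1}\ \text{ in }L^2_{\rm loc},\qquad \|\phi^{K+1}\|\ge\epsilon_K .
$$
We may assume that $x_n^{K+1}/t_n\to c_{K+1}\in[-\infty,\infty]$. Put $r_n^{K+1}=r_n^K-\phi^{K+1}(\cdot-x_n^{K+1})$.

By induction, $r_n^K(\cdot+x_n^j)\to0$ locally for $j\le K$, and $|x_n^i-x_n^j|\to\infty$ for $i\ne j$. So each $\phi^j$ is a profile of $q$. By Proposition 3.2 it is a cluster of velocity $c_j$. Weak convergence gives
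$$
\|q_0\|^2=\sum_{j\le K}m(Z(\phi^j))+\|r_n^K\|^2+o(1). \tag{7.1}
$$
In particular $\epsilon_K\to0$ if the process does not stop.

Applying the last assertion of Lemma 2.4 at each step, we find
$$
a(k;q_0)=\prod_{j\le K}a(k;\phi^j)\cdot\lim_{n\to\infty}a(k;r_n^K).
$$
By Lemma 2.5 and Hurwitz's theorem, the last factor has no zeros in a given compact subset of $S$ once $\epsilon_K$ is small. Hence the collections $Z(\phi^j)$ together make up exactly $Z$, with multiplicities. By (7.1), $m(Z)\le\|q_0\|^2$. We also see that $Z$ is empty exactly when $\epsilon_0=0$. This proves the last sentence of the theorem.

Fix $\varepsilon>0$. Take $K$ large, or take the last $K$ if the process stops, and then take $n$ large. The clusters $\phi^j(\cdot-x_n^j)$, $j\le K$, satisfy (1)–(3) at time $t_n$.

If $q_0\in H^1$, the mass and the energy bound $q(t)$ in $H^1$. The orthogonality behind (7.1) then gives $\limsup_n\|r_n^K\|_{H^1}\le\sup_t\|q(t)\|_{H^1}$. So (4) follows from $\|r\|_\infty^2\le C\|r\|_{\rm ul}\|r\|_{H^1}$.

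We have shown that every sequence $t_n\to\infty$ contains times at which a decomposition with error $\varepsilon$ exists. So the set of times at which none exists is bounded. Since $\varepsilon$ is arbitrary, the theorem follows. ∎

## 8. The structure of clusters

### 8.1. A Darboux transformation

Write $\mathsf q=u+iv$. Let $\varphi$ be a row of $N$ complex functions that are linearly independent and of class $H^2$ on each half-line $(-\infty,x)$. Suppose
$$
\varphi''+\mathsf q\varphi=\bar\varphi\Lambda \tag{8.1}
$$
for a constant matrix $\Lambda$. Put $\Omega=\int_{-\infty}^x\varphi^*\varphi$, $\Gamma=\Omega^{-1}$ and $\chi=\varphi\Gamma$, so that $\Gamma'=-\chi^*\chi$. Define the scalars
$$
\rho=\varphi\Gamma\varphi^*,\quad \sigma=\varphi'\Gamma\varphi^*,\quad \nu=\varphi'\Gamma\varphi'^*,\quad \ell=\bar\varphi\Lambda\Gamma\varphi^*,\quad \Theta=\nu-\operatorname{Re}(\ell+\rho\sigma)+\tfrac13\rho^3 .
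$$
They depend only on the span of the entries of $\varphi$.

**Lemma 8.1.** *Let $\tilde q=q+(2\rho',\,2\operatorname{Im}\sigma)$. Then*
$$
\chi''+\tilde{\mathsf q}\chi=\bar\chi\Lambda^T,\qquad |\tilde q|^2-|q|^2=-4\Theta'.
$$
*If $q=0$ and $\varphi'=\varphi\mathcal A$ for a constant matrix $\mathcal A$, then $\Theta=-\frac43\operatorname{Re}\operatorname{tr}\mathcal A^3$.*

*Proof.* Integrating (8.1) gives $\varphi^T\varphi'-\varphi'^T\varphi=\bar\Omega\Lambda-\Lambda^T\Omega$. Multiplying by $\bar\chi$ on the left and by $\Gamma$ on the right, we get
$$
\bar\varphi\Lambda\Gamma=\bar\chi\Lambda^T+\rho\varphi'\Gamma-\sigma\chi. \tag{8.2}
$$
Also $\rho'=2\operatorname{Re}\sigma-\rho^2$ and $\chi'=\varphi'\Gamma-\rho\chi$. Differentiating once more and using (8.2) gives
$$
\chi''+(\mathsf q+2\sigma+\rho'-\rho^2)\chi=\bar\chi\Lambda^T,
$$
which is the first identity.

Let $\ell_1=\bar\varphi\Lambda\Gamma\varphi'^*$. From (8.1) and (8.2),
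$$
\sigma'=\ell+\nu-\rho(\mathsf q+\sigma),\quad \nu'=2\operatorname{Re}(\ell_1-\mathsf q\bar\sigma)-|\sigma|^2,\quad \ell'=2\ell_1+|\sigma|^2-\rho(\nu+\ell).
$$
Therefore
$$
\Theta'=-u\rho'-\rho'^2-2v\operatorname{Im}\sigma-2(\operatorname{Im}\sigma)^2,
$$
which is the second identity.

In the free case choose the basis so that $\Omega=I$ at a given point. There $\mathcal A^*=\varphi^*\varphi-\mathcal A$. It follows that $2\operatorname{Re}\sigma=\rho^2$, $\nu=\rho\sigma-\ell$ and $2\operatorname{Re}\operatorname{tr}\mathcal A^3=\rho^3-3\rho\sigma+3\ell$. These give the value of $\Theta$. ∎

### 8.2. Removing zeros

Let $q$ be a cluster, and let $Z'$ be a finite subcollection of $Z(q)$ that is invariant under conjugation. Put $\Phi(x,k)=(1,i)\,\psi_1(x,k)$. Then
$$
\Phi''+\mathsf q\Phi=k^2\,\overline{\Phi(x,\bar k)} .
$$
Let $\varphi$ consist of the functions $\partial_k^j\Phi(\cdot,z)$, where $z\in Z'$ and $j$ is less than the multiplicity of $z$ in $Z'$. This row satisfies (8.1), and the eigenvalues of $\bar\Lambda\Lambda$ are the numbers $z^4$. We claim that
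$$
\|\tilde q\|^2=\|q\|^2-m(Z'). \tag{8.3}
$$

We compute the limits of $\Theta$. As $y\to-\infty$, use the basis
$$
\partial_k^j\big[e^{-\theta_1(y,k)}\Phi(x+y,k)\big]_{k=z}.
$$
These functions tend to $x^je^{zx}$ in $C^1_{\rm loc}$, and their images under $\partial_x^2+\mathsf q(\cdot+y)$ tend to $(x^je^{zx})''$. They decay exponentially for $x<0$, uniformly in $y$, because $|w(x+y)-w(y)|\le C|x|^{1/2}$. So their Gram matrix converges to the free one, which is positive definite. This proves the linear independence required in Lemma 8.1, and
$$
\Theta(-\infty)=-\tfrac43\sum_{Z'}\operatorname{Re}z^3 .
$$

Now let $y\to+\infty$. Let $z\in S_+$ be a zero of order $n$. Since $F_1\wedge F_2=a\Psi_-$ and neither factor vanishes,
$$
F_1=s(k)F_2+O((k-z)^n)
$$
with $s$ analytic and $s(z)\ne0$. So we may use the derivatives of $F_2$ in place of those of $F_1$. We normalize them by $e^{-\theta_2(y,k)}/d(k)$. The limits are then multiples of $x^je^{-izx}$. For $\bar z$ they are multiples of $x^je^{i\bar zx}$.

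For a real zero $\kappa$, the function $\Phi(\cdot+y,\kappa)$ tends to zero locally, while its norm on $(-\infty,0)$ has a positive limit. It therefore contributes nothing, in agreement with $\operatorname{Re}\kappa^{*3}=0$. Hence
$$
\Theta(+\infty)=-\tfrac43\sum_{Z'}\operatorname{Re}z^{*3}.
$$
Now (8.3) follows from Lemma 8.1. In particular $\|\tilde q\|$ is as small as we please when $Z'$ is large, as stated in Remark 1.5.

### 8.3. Proof of Theorem 1.3

Take $Z'=Z(q)$. Then $\tilde q=0$ by (8.3), so $\chi''=\bar\chi\Lambda^T$. Hence the entries of $\chi$ are exponential polynomials with the stated exponents. We have $\rho=-(\log\det\Gamma)'$ and $\sigma=\chi'\Gamma^{-1}\chi^*+\rho^2$. So the equation $\tilde q=0$ is (1.3).

Suppose that $Z(q)$ is one real zero $\kappa$. Then $\chi''=\kappa^2\bar\chi$ and $\chi\to0$ at $+\infty$. So $\chi=c_1e^{-\kappa x}$ with $c_1\ne0$ real, and
$$
\Gamma=\|\varphi\|_{L^2}^{-2}+\frac{c_1^2}{2\kappa}e^{-2\kappa x}.
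$$
This gives the soliton.

Suppose that $Z(q)=\{z,\bar z\}$. Then $\chi_1''=\bar z^2\bar\chi_2$ and $\chi_2''=z^2\bar\chi_1$. The analysis at $+\infty$ shows that $\Gamma\to0$, so $\Gamma=\int_x^\infty\chi^*\chi$. Thus
$$
\bar\chi_1=c_1e^{-zx}+c_2e^{izx},\qquad \chi_2=c_1e^{-zx}-c_2e^{izx}.
$$
If $c_1c_2=0$, then (1.3) is constant, which is impossible for a nonzero element of $L^2$. Formula (1.3) is unchanged when the entries of $\chi$ are rescaled, so we may take $c_1=1$.

Define $X,Y$ by $\lambda:=c_2e^{i\pi/4}e^{(1+i)zx}=-(\eta/\xi)e^{X+iY}$. Then $X'=\alpha$ and $Y'=\beta$. Integration gives
$$
\Gamma_{11},\ \Gamma_{22}=e^{-2\xi x}\Big(\frac1{2\xi}+\frac{|\lambda|^2}{2\eta}\pm\frac{\sqrt2}{\beta}\operatorname{Re}\lambda\Big),\qquad \Gamma_{12}=\frac{e^{-2zx}}{2z}(1-\lambda^2).
$$
Hence $\det\Gamma=e^{-4\xi x}|\lambda|^2\tau/(\alpha^2+\beta^2)$, and substitution in (1.3) gives (1.2). ∎

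## Appendix A. Facts from function theory

**Lemma A.1.** *Let $0<p\le1$.*

*(a) If $U\ge0$ is subharmonic in a disc $D$ of radius $R$, then $U\le C_pR^{-2/p}\|U\|_{L^p(D)}$ on the concentric disc of radius $R/2$.*

*(b) Let $U$ be subharmonic in a half-disc, with $\limsup U\le0$ at each point of the diameter. Then, on a smaller concentric half-disc, $U$ is at most $C\|U^+\|_{L^p}$ times the distance to the diameter.*

A bound by the $N$-th negative power of the distance to a line gives an $L^p$ bound for $p<1/N$. This is how we usually apply the lemma.

*Proof.* Part (a) is the Hardy–Littlewood lemma; see [12]. We may assume that $U$ is bounded, by shrinking $D$. Choose $k$ at which $\operatorname{dist}(k,\partial D)^{2/p}U(k)$ is at least half its supremum, and let $r=\frac12\operatorname{dist}(k,\partial D)$. Then $U\le CU(k)$ on the disc of radius $r$ about $k$. The mean value inequality gives
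$$
U(k)\le Cr^{-2}U(k)^{1-p}\|U\|_p^p,
$$
which proves (a).

For (b), extend $U^+$ by zero to the full disc and apply (a). Then compare $U$ with the harmonic measure of the circular arc of a smaller half-disc. ∎

**Lemma A.2.** *Let $H$ be harmonic in a sector $\Sigma$ of opening $\pi/2$. If $H\le C\varrho_\Sigma^N$, and $H(k_0)\ge-C$ at a fixed point $k_0$, then $|H|\le C'\varrho_\Sigma^{N'}$.*

*Proof.* Map $\Sigma$ conformally onto the unit disc, with $k_0\mapsto0$. Each of $\varrho_\Sigma$ and $(1-|\zeta|)^{-1}$ is bounded by a constant times a power of the other. Apply Harnack's inequality to $\max H-H$ on the disc of radius $(1+|\zeta|)/2$. ∎

Finally let $\mathsf P(k)=\gamma(k)/|k-k_*|^2$ for $k\in S_+$. The tangent disc $\Delta$ of Section 4 is a set $\{\mathsf P>\mathsf P_0\}$. For $f\in H^\infty(\Delta)$ define the *type*
$$
\operatorname{ty}(f)=-\limsup_{s\downarrow0}\ s\log|f(k_*+se^{-i\pi/4})| .
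$$
For $f\not\equiv0$ this is a fixed multiple of the point mass at $k_*$ of the singular measure of $f$. The canonical factorization [14, Chapter II] gives the following.

**Lemma A.3.** *The type is nonnegative, finite for $f\not\equiv0$, and additive on products. One has $\operatorname{ty}(f)\ge s$ if and only if $|f|\le\|f\|_\infty e^{-s(\mathsf P-\mathsf P_0)}$ on $\Delta$. In particular, the condition $\operatorname{ty}(f)\ge s$ is preserved under sums and under uniformly bounded pointwise limits.*
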